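\documentclass[reqno,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2cm]{geometry}
\usepackage[hidelinks]{hyperref}

\makeatletter
\def\paragraph{\@startsection{paragraph}{4}\z@{3pt}{-\fontdimen2\font}{\normalfont\bfseries}}
\makeatother

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb F_2}
\newcommand{\E}{\mathbb E}
\newcommand{\Pp}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\cD}{\mathcal D}
\DeclareMathOperator{\bs}{bs}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\lev}{lev}

\title{Large cliques and independent sets in pseudorandom graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

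\begin{document}

\begin{abstract}
We prove that every $(n,d,\lambda)$-graph of density $1/2$ has a clique and an independent set of order at least $(2-o(1))\log_2(d/\lambda)$. This doubles the classical bound, and the constant $2$ cannot be improved. In particular, every optimally pseudorandom graph of density $1/2$ has clique number at least $(1-o(1))\log_2 n$. The proof rests on an inverse theorem: if neighbourhoods of cliques lose pseudorandomness too quickly, then a large part of the graph comes from a symplectic form over $\F$.
\end{abstract}

\maketitle

\section{Introduction}

The clique number and the independence number are among the first parameters by which a pseudorandom graph is compared with a random one. In $G(n,1/2)$ both are typically $(2+o(1))\log_2n$, and the greedy algorithm finds half of this. For deterministic graphs, the comparison goes back to Thomason~\cite{Tho87}. It is usually made in the following spectral setting, surveyed in~\cite{KS06}.

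\begin{definition}
An \emph{$(n,d,\lambda)$-graph} is a $d$-regular graph on $n$ vertices whose adjacency eigenvalues, apart from one copy of $d$, lie in $[-\lambda,\lambda]$. It is \emph{optimally pseudorandom} if $\lambda=O(\sqrt d)$.
\end{definition}

The standard lower bounds come from a single argument. One repeatedly chooses a vertex and passes to its neighbourhood, or to its non-neighbourhood, until about $\lambda n/d$ vertices remain and the expander mixing lemma gives no more information. In sparse graphs, Alon, Krivelevich and Sudakov~\cite{AKS99} obtained independent sets of order $\Omega(n\log(d/\lambda)/d)$ in this way. Diskin, Lichev, Krivelevich and Markbreit~\cite{DLKM} recently found induced cycles of the same order. They asked about the leading term of their bound, and about the graphs that a dense pseudorandom graph has to contain.

The same argument shows that an optimally pseudorandom $K_k$-free graph has density $O(n^{-1/(2k-3)})$. This is tight for $k=3$ by Alon~\cite{Alo94}, and for $k=4$ by Han, Ihringer and Van Maldeghem~\cite{HIV}. For general $k$, the construction of Bishnoi, Ihringer and Pepe~\cite{BIP20} has density $n^{-1/(k-1)}$, which leaves a factor of two in the size of the clique. The survey of Morris~\cite{Mor26} records the common belief that the greedy bound is the truth.

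This factor of two is already present at density $1/2$. There the greedy argument gives a clique of order $(1-o(1))\log_2(d/\lambda)$, which never exceeds $(1/2+o(1))\log_2n$, whereas symplectic graphs have clique number about $\log_2n$. The closest earlier result that we know of is due to Kim, Yip and Yoo~\cite{KYY}. They used a Ramsey-type argument to find a clique \emph{or} an independent set of order about $\log_{3.01}n$ when $\lambda=O(\sqrt n)$. Our main result closes the gap at density $1/2$, for each of the two parameters and for all $\lambda$.

\begin{theorem}\label{th:main}
For every $\eps>0$ there is $C>0$ such that every $(n,d,\lambda)$-graph with $|d-n/2|\le\lambda$ contains both a clique and an independent set of order at least $(2-\eps)\log_2(d/\lambda)-C$.
\end{theorem}

The constant $2$ is optimal. Join two non-zero vectors of $\F^{2r}$ if their symplectic product is $1$. This gives a strongly regular graph with $n=4^r-1$, $d=2^{2r-1}$ and $\lambda=2^{r-1}$. A clique of order $k$ has Gram matrix $J-I$, of rank at least $k-1$, so $k\le2r+1=2\log_2(d/\lambda)+1$. Blowing up the vertices into independent sets gives examples with larger $\lambda$, and taking complements gives examples for independent sets.

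For $\lambda=n^{1/2+o(1)}$, the theorem gives cliques of order $(1-o(1))\log_2n$. This applies, for instance, to all conference graphs. Thus the spectrum alone guarantees, asymptotically, what the greedy algorithm achieves in $G(n,1/2)$.

In fact, we only use the $4$-cycle condition of Chung, Graham and Wilson~\cite{CGW89}. Given a graph $G$, set $f(u,v)=1$ if $uv\in E(G)$ and $f(u,v)=-1$ otherwise (also when $u=v$). For a probability measure $\nu$ on $V(G)$, define
\[
\tau(\nu)=\E_{v_1,\dots,v_4\sim\nu}\,f(v_1,v_2)f(v_2,v_3)f(v_3,v_4)f(v_4,v_1)>0 .
\]

\begin{theorem}\label{th:tau}
For every $\eps>0$ there is $C>0$ such that, for every graph $G$ and every probability measure $\mu$ on $V(G)$, the clique number of $G$ is at least $(1-\eps)\log_2(1/\tau(\mu))-C$.
\end{theorem}

To deduce Theorem~\ref{th:main}, let $\mu$ be uniform. The matrix $(f(u,v))$ has all eigenvalues in $[-2\lambda,2\lambda]$, and their squares sum to $n^2$. Hence $\tau(\mu)\le(2\lambda/n)^2$. The same holds for the complement of $G$ with $\lambda+1$ in place of $\lambda$, and $\lambda\ge1$ unless $G$ is empty.

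\paragraph{Plan of the paper.} Section~\ref{s:outline} describes the strategy. Section~\ref{s:pre} fixes notation and gathers general tools. Theorem~\ref{th:tau} is proved in Section~\ref{s:proof}, and Section~\ref{s:conc} discusses what remains open.

\section{Proof outline}\label{s:outline}

Write $\tau(\mu)=2^{-m}$. We look for a clique of some order $b$ whose common neighbourhood carries a measure $\nu$ with $\tau(\nu)\le2^{(1+\eta)b}\tau(\mu)$. We call this a \emph{step}. Repeating steps gives the theorem.

A random clique need not give a step. Join two vectors of $\F^m$ if their symplectic product is $0$. A random clique of order $b$ spans a totally isotropic subspace $L$, and its neighbourhood $L^\perp$ is a blow-up of the same graph in dimension $m-2b$. So $\tau$ grows by $4^b$. In this example there are other cliques to use: the whole of $L$ is a clique with the same neighbourhood. We assume that no step exists, and show that $G$ resembles this example closely enough to contain a step after all.

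\subsection*{Finding coordinates}
We expand the value of $\tau$ on the neighbourhood of a random clique into signed subgraph densities. The absence of steps forces many long products of rows of $f$ to be biased (Lemma~\ref{l:long}). From this we obtain many products of four rows that are almost constant on a fixed set (Lemma~\ref{l:short}). The polynomial Freiman--Ruzsa theorem then gives two sets, the \emph{source} and the \emph{reservoir}, between which $f$ is close to an inner product in dimension about $m$ (Lemma~\ref{l:model}).

\subsection*{Using the coordinates}
The effect on the reservoir of a clique in the source is now governed by the subspace that it spans. Only a $2^{-\Omega(b^2)}$ fraction of the $b$-dimensional subspaces increase $\tau$ too much (Lemma~\ref{l:moment}). Hence the cliques of the source concentrate on very few subspaces.

We use this three times, for increasing values of $b$, each a small constant multiple of $m$. The first use shows that $f$ is close to linear between suitable parts of the source (Lemma~\ref{l:rows}). The second shows that $f$ is close to an inner product on all pairs from a single set (Lemma~\ref{l:square}). The third makes the error rate small compared with the dimensions lost so far (Lemma~\ref{l:low}). Witt's theorem then produces a clique inside a uniformly random non-degenerate subspace of almost the same dimension. This clique gives a step.

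\section{Notation and preliminaries}\label{s:pre}

Logarithms are in base $2$. A \emph{measure} is a probability measure on $V=V(G)$, and $\nu_A$ is $\nu$ conditioned on $A$. Vertices in an expectation are sampled independently. We omit roundings that play no role.

Put $g=1+f\in\{0,2\}$. For tuples of vertices $x$ and $y$, let $N(x)$ be the common neighbourhood of $x$, and set
\[
f_y(v)=\prod_if(y_i,v),\qquad \bs_\nu(y)=\E_{v\sim\nu}f_y(v),\qquad g_x(y)=\prod_{i,l}g(x_i,y_l),\qquad K(x)=\prod_{i<j}g(x_i,x_j).
\]
We call $\bs_\nu(y)$ the \emph{bias} of $y$. For $x\sim\nu^b$, the \emph{weight} of an event $\mathcal E$ is $\E K(x)\one_{\mathcal E}$. Only cliques contribute to it.

Throughout, $\mu$ is a measure with $\tau(\mu)\le\tau\coloneqq2^{-m}$, and asymptotic notation refers to $m\to\infty$. A measure $\nu$ is \emph{$s$-bounded} if $\nu\le2^s\mu$. A map on $V$ is \emph{$s$-spread} under $\nu$ if each of its fibres has measure at most $2^{s-m}$.

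\subsection{Pseudorandomness and counting}

\begin{lemma}\label{l:basic}
Let $\nu$ be a measure, and let $\alpha,\alpha_1,\dots,\alpha_4\colon V\to[-1,1]$.
\begin{enumerate}[\rm(i)]
\item We have $|\E\prod_{i\in\mathbb Z_4}f(v_i,v_{i+1})\alpha_i(v_i)|\le\tau(\nu)$. In particular, $\nu(A)^4\tau(\nu_A)$ is increasing in $A$, and $\tau(\nu)\le2^{4s}\tau$ if $\nu$ is $s$-bounded.
\item The operator $F$ on $L^2(\nu)$ with kernel $f$ has norm at most $\tau(\nu)^{1/4}$.
\item We have $\E_y(\E_vf(y,v)\alpha(v))^2\le\tau(\nu)^{1/2}$ and $\E_{y,y'}(\E_vf(y,v)f(y',v)\alpha(v))^2\le\tau(\nu)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\tau(\nu)=\operatorname{tr}F^4$, all of these follow from H\"older's inequality for Schatten norms.
\end{proof}

We also use Lindsey's inequality. If $\phi,\psi\colon V\to\F^R$ are $s$-spread under $\nu$ and $\nu'$ respectively, and $|\alpha|,|\alpha'|\le1$, then
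\begin{equation}\label{eq:lindsey}
\big|\E_{x\sim\nu,\,y\sim\nu'}\,\alpha(x)\alpha'(y)(-1)^{\langle\phi x,\psi y\rangle}\big|\le2^{R/2+s-m}.
\end{equation}

\begin{lemma}\label{l:count}
Let $H$ be a graph on $h\le m/100$ vertices, and sample each $x_i$, $i\in V(H)$, from some $(m/100)$-bounded measure. If $S\subseteq V(H)$ and $\Psi$ is a function of $x_S$ with $|\Psi|\le1$, then
\[
\E\,\Psi\prod_{ij\in E(H)}g(x_i,x_j)=\E\,\Psi\prod_{ij\in E(H[S])}g(x_i,x_j)\pm2^{-m/5}.
\]
\end{lemma}
\begin{proof}
Delete the edges outside $H[S]$ one at a time. When $ij$ is deleted, $\Psi$ depends on at most one of $x_i,x_j$. By Lemma~\ref{l:basic}(ii), the expectation changes by at most $2^{m/100}\tau^{1/4}4^h$ times the expected product over the remaining edges that avoid $i$ and $j$. By induction on $h$, this last expectation is at most $2$.
\end{proof}

Let $b\le m/200$ and let $\nu$ be $(m/100)$-bounded. By Lemma~\ref{l:count}, the total weight is $1+o(1)$. Call $x$ \emph{typical} if $1/2\le\E_{u\sim\nu}g_z(u)\le2$ for every subtuple $z$ of $x$. The lemma gives $\E K(x)(\E_ug_z(u)-1)^2\le4\cdot2^{-m/5}$ for each subtuple, so the atypical tuples have weight $o(1)$. The same is true if $u$ is drawn from another $(m/100)$-bounded measure.

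The next lemma is a version of the argument of Kleitman and Winston~\cite{KW82}.

\begin{lemma}\label{l:kw}
Let $H$ be a graph on $V$, let $0<p\le1$, and put $\sigma=p^r/(2r)$. Suppose that all atoms of $\nu$ are at most $\sigma$, and that $x\sim\nu^r$ is a clique of $H$ with probability more than $2^rp^{\binom r2}$. Then there is a set $A$ with $\nu(A)>\sigma$ such that $\nu_A(N_H(v))>p$ for all $v\in A$.
\end{lemma}
\begin{proof}
Otherwise, every non-empty set $S$ contains a vertex $v$ with $\nu(N_H(v)\cap S)\le p\nu(S\setminus v)+\sigma$. Let $t_j(S)$ be the measure of the ordered $j$-cliques in $S$. Put $\sigma_1=0$ and $\sigma_j=(\sigma+\sigma_{j-1})/p$. We claim that $t_j(S)\le p^{\binom j2}(\nu(S)+\sigma_j)^j$. This follows by induction on $j$ and $|S|$, using convexity and
\[
t_j(S)-t_j(S\setminus v)=j\nu(v)\,t_{j-1}(N_H(v)\cap S)\le j\nu(v)\,p^{\binom j2}(\nu(S\setminus v)+\sigma_j)^{j-1}.
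\]
As $\sigma_r\le1/2$, the case $j=r$, $S=V$ contradicts the hypothesis.
\end{proof}

Finally, we need a theorem of Alekseev~\cite{Ale93} and of Bollob\'as and Thomason~\cite{BT97}. If a hereditary class of graphs omits some bipartite graph, some split graph and the complement of some bipartite graph, then it has $2^{o(a^2)}$ members on $[a]$ as $a\to\infty$.

\subsection{Linear algebra}

For each square matrix $Q$ over $\F$, fix a matrix $Q^-$ with $QQ^-Q=Q$. The \emph{principal corank} of $Q$ is the largest corank of a principal submatrix.

\begin{lemma}\label{l:schur}
If a $b\times b$ matrix $Q$ has principal corank at least $\eps b$, then there are disjoint sets $P,I\subseteq[b]$ with $|I|=\lceil\eps^2b/8\rceil$ and $Q[I,I]=Q[I,P]\,Q[P,P]^-Q[P,I]$.
\end{lemma}
\begin{proof}
Let $\cor(S)$ be the corank of $Q[S,S]$, and choose $S$ maximising $\cor(S)-\eps|S|/2$. Then $|S|\ge\eps b/2$. For $D\subseteq S$, the left kernel and the right kernel of $Q[S,S]$ both project onto subspaces of $\F^D$ of dimension at least $\cor(S)-\cor(S\setminus D)\ge\eps|D|/2$.

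Let $I\subseteq S$ be maximal such that both kernels project onto all of $\F^I$. By maximality, $S$ is the union of two sets, on each of which one of the kernels has a projection of dimension $|I|$. Hence $|S|\le4|I|/\eps$. With $P=S\setminus I$, the rows of $Q[S,S]$ indexed by $I$ are combinations of those indexed by $P$, and likewise for the columns. This gives the identity, and we may then shrink $I$.
\end{proof}

We use the following standard facts about a non-degenerate alternating space $(E,\beta)$ over $\F$; see~\cite{Tay92}. Such a space is determined by its dimension. By Witt's theorem, its isometry group is transitive on the non-degenerate subspaces of a given dimension, on the non-zero vectors, and on the pairs of distinct non-zero vectors with a given product. By the formula for the order of this group, at least a quarter of the subspaces of any even dimension are non-degenerate.

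\subsection{Additive combinatorics}

We rely on two results about sets $A\subseteq\F^n$ and $K\ge2$. The Balog--Szemer\'edi--Gowers theorem (see~\cite{TV06}) states that if $A$ has at least $|A|^3/K$ additive quadruples, then some $A'\subseteq A$ satisfies $|A'|\ge K^{-O(1)}|A|$ and $|A'+A'|\le K^{O(1)}|A'|$. The polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao~\cite{GGMT} states that if $|A+A|\le K|A|$, then $A$ is covered by $2K^{12}$ cosets of a subspace of size at most $|A|$. We combine them as in the flattening argument of Bourgain and Gamburd~\cite{BG08}.

\begin{lemma}\label{l:pfr}
There is an absolute constant $C_0$ with the following property. If $K\ge2$ and $p$ is a probability distribution on $\F^n$ with $\|p*p\|_2^2\ge\|p\|_2^2/K$, then some affine subspace $H$ satisfies $|H|\le\|p\|_2^{-2}$ and $p(H)\ge K^{-C_0}$.
\end{lemma}
\begin{proof}
Let $\rho=\|p\|_2^2$ and $A=\{z:\rho/(100K)\le p(z)\le100K\rho\}$, so $|A|\le100K/\rho$. The larger values of $p$ have $\ell^1$-norm at most $1/(100K)$, and the smaller ones have squared $\ell^2$-norm at most $\rho/(100K)$. By Young's inequality, $\|p\one_A*p\one_A\|_2^2\ge\rho/(2K)$. So $A$ has at least $K^{-O(1)}\rho^{-3}$ additive quadruples, and in particular $|A|\ge K^{-O(1)}/\rho$. The two theorems give a coset of size at most $|A|$ and measure at least $K^{-O(1)}$. Split it into at most $200K$ smaller cosets and take the heaviest.
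\end{proof}

For $w\in V^M$, define $Y_w\colon V\to\F^M$ by $(-1)^{Y_w(y)_l}=f(y,w_l)$. The next lemma passes from linear relations on a random sample of columns to relations on a large set of columns. Its proof is a sample compression argument.

\begin{lemma}\label{l:learn}
Let $\nu,\nu'$ be measures and let $\phi\colon V\to\F^R$. Let $R,M\le2m$ and $M'\le M$, and let $\kappa,\delta>0$ satisfy $k\coloneqq\kappa/\delta\le M'/2$. Suppose that, with probability at least $2^{-M}$ over $w\sim\nu'^M$, there is a set of $\nu$-measure at least $2^{-\kappa}$ on which some $M'$ coordinates of $Y_w$ are affine functions of $\phi$ and the other coordinates. Then there are a map $\phi'\colon V\to\F^{M-M'}$ and sets $A,B$ with
\[
\nu(A)\ge2^{-\kappa},\qquad\nu'(B)\ge2^{-(6M+10km)/M'},
\]
such that for each $v\in B$ some affine function $\zeta_v$ satisfies $\Pp_{y\sim\nu_A}\big(f(y,v)\ne(-1)^{\zeta_v(\phi y,\phi'y)}\big)\le\delta$.
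\end{lemma}
\begin{proof}
At the cost of a factor $2^{-M}$ in probability, fix the $M'$ positions and the vertices in the other positions. The latter define $\phi'$. Given a successful outcome, start with $A=V$. As long as one of the $M'$ relations fails on more than a $\delta$ fraction of $A$, replace $A$ by the part of $A$ where it holds. Since $\nu(A)\ge2^{-\kappa}$ at all times, this happens at most $k$ times.

The final set $A$ is determined by the positions used, the vertices in them and the affine functions. There are at most $2^{M+5km}$ choices for the positions and functions. Fix the best choice, and then fix the vertices by averaging. This determines $A$; let $B$ be the set of all $v$ having the stated property. The at least $M'/2$ remaining vertices of $w$ all lie in $B$ with probability at least $2^{-3M-5km}$, which gives the bound on $\nu'(B)$.
\end{proof}

\section{Proof of Theorem~\ref{th:tau}}\label{s:proof}

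\subsection{Setup and parameters}

Fix $\eta\in(0,1/10)$. A \emph{step} is a clique $x$ with $|x|\ge1/\eta$, together with a measure $\nu$ supported on $N(x)$ such that $\tau(\nu)\le2^{(1+\eta)|x|}\tau$. We write $\bs=\bs_\mu$.

\begin{proposition}\label{p:step}
Let $m$ be large in terms of $\eta$. If $\tau(\mu)\le2^{-m}$ and $|\bs(v)|\le2^{-m/20}$ for every vertex $v$ in the support of $\mu$, then a step exists.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{th:tau}, assuming Proposition~\ref{p:step}]
Suppose that $\tau(\mu)\le2^{-m'}$ with $m'$ large. By Lemma~\ref{l:basic}(iii), the vertices with $|\bs(v)|>2^{-m'/10}$ have measure at most $2^{-3m'/10}$. After conditioning on the other vertices, the proposition applies with $m=m'-1$. We obtain a clique $x$ and a measure $\nu$ on $G[N(x)]$ with $\tau(\nu)\le2^{-m'+(1+2\eta)|x|}$. Iterating gives a clique of order at least $(m'-O_\eta(1))/(1+2\eta)$.
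\end{proof}

From now on, we assume that $\mu$ satisfies the hypotheses of Proposition~\ref{p:step} and that \emph{there is no step}. We reset $\eps=\eta^2/1000$, put $\Lambda=100/\eps^2$, and fix $\delta>0$ small in terms of $\eps$, with $t=1/\delta$ an integer. The notation $s\ll b\ll m$ means that $s/b$ and $b/m$ are positive constants which are small enough in terms of $\eta$ and $\delta$.

\begin{definition}
Given $\phi,\psi\colon V\to\F^R$, a pair $(x,u)$ is \emph{noisy} if $f(x,u)\ne(-1)^{\langle\phi x,\psi u\rangle}$. An \emph{$(s,\delta)$-model} is a quadruple $(\nu,\pi,\phi,\psi)$ such that:
\begin{itemize}
\item the \emph{source} $\nu$ and the \emph{reservoir} $\pi$ are $s$-bounded measures, and $R\le m+s$;
\item $\phi$ is $s$-spread under $\nu$, and $\psi$ is $s$-spread under $\pi$;
\item for every $x$ in the support of $\nu$, the pair $(x,u)$ with $u\sim\pi$ is noisy with probability at most $\delta$.
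\end{itemize}
\end{definition}

\begin{lemma}\label{l:clean}
Let $s\ge7$, let $\nu,\pi$ be $s$-bounded, and let $\phi,\psi\colon V\to\F^R$ with $R\le m+s$. Suppose that a pair drawn from $\nu\times\pi$ is noisy with probability at most $\delta'\le10^{-3}$. Then $(\nu_X,\pi_U,\phi,\psi)$ is a $(5s,20\delta')$-model for some sets $X,U$ with $\nu(X),\pi(U)\ge1/2$.
\end{lemma}
\begin{proof}
On each side, delete the vertices that are noisy with more than $1/8$ of the other side. If two remaining vertices $x,x'$ have $\phi x=\phi x'$, then $\bs_\pi(x,x')\ge1/2$. By Lemma~\ref{l:basic}(iii), such pairs have measure at most $4\cdot2^{4s}\tau$. So we may delete all fibres of measure more than $40\cdot2^{4s}\tau$, losing at most $1/10$. Do the same for $\psi$. Finally, delete the source vertices that are noisy with more than $10\delta'$ of $\pi$.
\end{proof}

\subsection{Long biased products}

\begin{lemma}\label{l:long}
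For every $\delta_0>0$ there are constants $a,c>0$ such that, for some integer $r\in[9/\delta_0,2a]$,
\[
\Pp_{y\sim\mu^r}\big(|\bs(y)|\ge2^{-\delta_0r}\big)\ge c\tau .
\]
\end{lemma}
\begin{proof}
Choose $\gamma$ small in terms of $\eta$, put $\xi=\delta_0\gamma^2/10$, and let $a$ be a large constant. All vertices are sampled from $\mu$. Write $k=\gamma a/2$ and $M_r=\E|\bs(y_1,\dots,y_r)|^k$. We will find $r\in[\gamma a,2a]$ with
\begin{equation}\label{eq:Mr}
M_r\ge2^{-2\xi a^2}\tau .
\end{equation}
This suffices, since Lemma~\ref{l:basic}(iii) gives $M_r\le\Pp(|\bs(y)|\ge2^{-\delta_0r})+2^{-\delta_0r(k-2)}\tau$.

Let $x=(x_1,\dots,x_a)$, let $C=(v_1,\dots,v_4)$, and put $\chi(C)=\prod_{i\in\mathbb Z_4}f(v_i,v_{i+1})$. Then $\E_C\,\chi(C)g_x(C)$ equals $(2^a\mu(N(x)))^4\tau(\mu_{N(x)})$. As there is no step, Lemma~\ref{l:count} gives
\[
\E\,K(x)\chi(C)g_x(C)\ge\tfrac12\,2^{(1+\eta)a}\tau .
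\]
Expand $g_x(C)$ as a sum over sequences $\theta=(\theta_1,\dots,\theta_a)$ of subsets of $C$, where $x_i$ contributes $\prod_{v\in\theta_i}f(x_i,v)$. By Lemma~\ref{l:basic}(i), each term is at most $2\tau$ in absolute value. There are at most $2^{(1+\eta/2)a}$ sequences in which at most one non-empty value occurs $100\gamma a$ times or more. Hence some term of absolute value at least $16^{-a}\tau$ has two distinct non-empty values $\theta_A,\theta_B$, taken on index sets $A,B$ of size at least $100\gamma a$. We may assume that $\theta_A\ne C$.

In this term, expand $K(x)$ as a sum over graphs $F$ on $[a]$. Let $F^+$ consist of $F$, the cycle $C$ and the edges given by $\theta$. The term corresponding to $F$ is $t_F=\E\prod_{uv\in E(F^+)}f(u,v)$, where we identify vertices with their variables.

Suppose that $F$ has disjoint $5$-sets between which the edges form exactly a perfect matching. Fixing all other variables and applying Lemma~\ref{l:basic}(ii) to $f^{\otimes5}$ gives $|t_F|\le\tau^{5/4}$. The graphs without such $5$-sets form a hereditary class with $2^{o(a^2)}$ members on $[a]$, by the theorem of Alekseev and Bollob\'as--Thomason. So some $F$ in this class satisfies
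\begin{equation}\label{eq:tF}
|t_F|\ge2^{-\xi a^2}\tau .
\end{equation}
Let $A_1$ be the set of vertices in $A$ with at least $\gamma a$ neighbours in $A$.

\smallskip\emph{Case 1: $|A_1|\ge\gamma a$.} Choose $A''\subseteq A_1$ of size $k$, and put $A'=A\setminus A''$. Each $j\in A''$ has a set $S_j$ of at least $\gamma a/2$ neighbours in $A'$. Choose $v\in C\setminus\theta_A$, and fix all variables other than $v$ and $x_A$. The averages over $v$ and over $x_A$ factorise. The first is the bias of a tuple of length at least two, so its expected absolute value is at most $\tau^{1/2}$. The second has the form
\[
\Xi=\E\,\alpha(x_{A'})\alpha'(x_{A''})\prod_{j\in A''}f_{x_{S_j}}(x_j),\qquad|\alpha|,|\alpha'|\le1 .
\]
By the Cauchy--Schwarz and H\"older inequalities, $\Xi^2\le\E_{x,x'}\prod_{j\in A''}|\bs(x_{S_j},x'_{S_j})|\le\max_jM_{2|S_j|}$. Thus \eqref{eq:tF} implies \eqref{eq:Mr}.

\smallskip\emph{Case 2: $|A_1|<\gamma a$.} In $A\setminus A_1$, repeatedly choose an edge and delete the neighbourhoods of its ends. The chosen edges form an induced matching, so there are at most four of them. We are left with an independent set $I\subseteq A$ of size at least $91\gamma a$. If $k$ vertices of $I$ have degree at least $\gamma a$ in $F^+$, then averaging over them and using H\"older's inequality gives $|t_F|\le M_r$ for some $r\in[\gamma a,2a]$. This implies \eqref{eq:Mr}.

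Otherwise, choose $I_0\subseteq I$ consisting of $20$ vertices of degree less than $\gamma a$. The set $B'$ of vertices of $B$ with no neighbour in $I_0$ has size at least $20$. For every non-empty set $S$ of variables we have $\E|\bs(S)|^{20}\le\tau$. Indeed, this is the hypothesis on $\mu$ if $|S|=1$, and Lemma~\ref{l:basic}(iii) otherwise.

If $B'$ spans an edge, average over $I_0$ and over the ends of that edge. Lemma~\ref{l:basic}(ii) and H\"older's inequality give $|t_F|\le\tau^{1/4}\cdot\tau$. If $B'$ is independent, average over $I_0$ and over $20$ vertices of $B'$. Since $\theta_A\ne\theta_B$, H\"older's inequality gives $|t_F|\le\E|\bs(S)|^{20}|\bs(S')|^{20}$ for some distinct non-empty sets $S,S'$. Averaging first over a variable that lies in only one of them bounds this by $\tau^{1/2}\cdot\tau$. Both outcomes contradict \eqref{eq:tF}.
\end{proof}

\subsection{Short products and the first model}

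\begin{lemma}\label{l:short}
For every small $\delta_0>0$ there is a constant $c>0$ with the following property. There are a set $W$ with $\mu(W)\ge c$, a sign $e$, and a set of quadruples $q\in V^4$ of $\mu^4$-measure at least $c\tau$, each of which satisfies $\Pp_{v\sim\mu_W}(f_q(v)\ne e)\le7\delta_0$.
\end{lemma}
\begin{proof}
Take $r$ from Lemma~\ref{l:long} and put $\gamma=2^{-\delta_0r}$. Let $\cD$ be the set of $r$-tuples with absolute bias at least $\gamma$. Below, all measures are powers of $\mu$, and $c_1,c_2,\dots$ are positive constants. Write an $r$-tuple as $(y_1,\dots,y_J,z)$, where the $y_j$ are pairs, $z$ has length $2$ or $3$, and $J\ge r/3$.

Call two pairs $p,p'$ \emph{close} if $|\bs(p,p')|\ge\gamma^2/2$. By Lemma~\ref{l:basic}(iii), the pairs close to a given pair have measure at most $4\tau/\gamma^4$. Suppose that $n'$ pairs $p$, no two of them close, all satisfy $|\E f_ph|\ge\gamma$ for the same function $h\colon V\to\{\pm1\}$. Then $\gamma^2n'^2\le\|\sum\pm f_p\|_2^2\le n'+\gamma^2n'^2/2$, so $n'\le2/\gamma^2$.

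Set $\cD_J=\cD$. For $j=J,\dots,1$, let $\cD_{j-1}$ consist of those tuples in $\cD_j$ for which there is a set of measure at least $c_1\tau$ of pairs $p$, close to $y_j$, such that replacing $y_j$ by $p$ gives a tuple in $\cD_j$. Fix all entries except $y_j$, and take a maximal family of discarded values of $y_j$ no two of which are close. It has at most $2/\gamma^2$ members, and every discarded value is close to one of them. So the discarded values have measure at most $2c_1\tau/\gamma^2$. For small $c_1$, it follows that $\cD_0$ has measure at least $c_2\tau$.

Let $(y,z)\in\cD_0$. Replacing $y_1,\dots,y_J$ in turn gives a set, of measure at least $(c_1\tau)^J$, of tuples $p=(p_1,\dots,p_J)$ with $(p,z)\in\cD$ and each $p_j$ close to $y_j$. For independent $p,p'$ from this set, Cauchy--Schwarz gives $\E|\bs(p,p')|\ge\gamma^2$. Hence $|\bs(p,p')|\ge\gamma^2/2$ with probability at least $\gamma^2/2$. Moreover, the tuples $y$ that extend to $\cD_0$ have measure at least $c_2\gamma^2$, because for each $y$ the possible $z$ have measure at most $\tau/\gamma^2$.

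Let $\mathcal T$ be the set of triples of pairs $(y_1,p_1,p'_1)$ with $p_1$ and $p_1'$ close to $y_1$. It has measure $O(\tau^2)$. We have found a subset of $\mathcal T^J$ of measure at least $c_3\tau^{2J}$ on which $|\bs(p,p')|\ge\gamma^2/2$. In particular, $\mathcal T$ has measure $\Theta(\tau^2)$. Let $\Pi$ be the law of the quadruple $(p_1,p_1')$ for a random element of $\mathcal T$. Then $\Pi\le O(1/\tau)\mu^4$, and
\[
\Pp_{q_1,\dots,q_J\sim\Pi}\Big(\Big|\E_v\prod_jf_{q_j}(v)\Big|\ge\gamma^2/2\Big)\ge c_4 .
\]

We now use weak regularity, as in Frieze and Kannan~\cite{FK99}. Put $c_5=c_4\gamma^2/(16J)$. There is a partition of $V^4$ into at most $2^{1/c_5^2}$ parts such that the $\Pi$-average $\bar f_q$ of $f_q$ over the part of $q$ satisfies $\E_q|\E_v(f_q-\bar f_q)\alpha|\le c_5$ for all $\alpha\colon V\to[-1,1]$. Indeed, if $\alpha$ violates this, then splitting each part according to the sign of $\E_v(f_q-\bar f_q)\alpha$ increases $\E_q\|\bar f_q\|_2^2$ by at least $c_5^2$.

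Replacing the factors one at a time shows that $\E_v\prod_j|\bar f_{q_j}|\ge\gamma^2/4$ with probability at least $c_4/2$. Discard the parts of very small measure and apply H\"older's inequality. We find a part $P$ with $\Pi(P)\ge c_6$ whose average $\bar f$ satisfies $\E_v|\bar f|^J\ge\gamma^2/4$. So there are a sign $e$ and a set $W$ with $\mu(W)\ge\gamma^2/16$ on which
\[
e\bar f\ge(\gamma^2/8)^{1/J}\ge2^{-7\delta_0}\ge1-7\delta_0 .
\]
By Markov's inequality, at least half of $P$, measured by $\Pi$, has the required property.
\end{proof}

\begin{lemma}\label{l:model}
For every constant $\sigma>0$ there is a $(\sigma m,\delta)$-model in which one coordinate of $\phi$ is identically $1$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{l:short} with $\delta_0$ small in terms of $\sigma$ and $\delta$. Let $M=2m$ and $w\sim\mu_W^M$, and let $p_w$ be the law of $Y_w(y)$ for $y\sim\mu$. By Lemma~\ref{l:basic}(iii),
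\[
\E_w\|p_w\|_2^2=\E_{y,y'}\Big(\frac{1+\bs_{\mu_W}(y,y')}2\Big)^M\le0.6^M+\frac{25\tau}{\mu(W)^2}=O(\tau).
\]
On the other hand, $\|p_w*p_w\|_2^2=p_w^{*4}(0)=\max_zp_w^{*4}(z)$. Taking $z$ to be a suitable constant vector gives $\E_w\|p_w*p_w\|_2^2\ge c\tau(1-7\delta_0)^M\ge c\tau2^{-21\delta_0m}$. Put $K=2^{22\delta_0m}$. Then the random variable $\|p_w*p_w\|_2^2-(\|p_w\|_2^2+\tau)/K$ is at most $1$ and has mean at least $\tau/K$. So it is positive with probability at least $\tau/K\ge2^{-M}$.

When it is positive, we have $\|p_w\|_2^2\ge\tau/K$. Lemma~\ref{l:pfr} then gives an affine subspace of dimension at most $R=(1+22\delta_0)m$ and $p_w$-measure at least $K^{-C_0}$. On this subspace, $M-R$ of the coordinates are affine functions of the others.

Apply Lemma~\ref{l:learn} with $\phi$ trivial, $M'=M-R$, $\kappa=22C_0\delta_0m$ and error $\sqrt{\delta_0}$. We obtain sets $A,B$ of $\mu$-measure at least $2^{-O(\sqrt{\delta_0}m)}$ and a map $\phi'\colon V\to\F^R$. Put $\phi=(\phi',1)$, so that each $\zeta_v$ becomes a linear function $\langle\phi\,\cdot\,,\psi v\rangle$. Now apply Lemma~\ref{l:clean} to $\mu_A$ and $\mu_B$.
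\end{proof}

\subsection{Bad subspaces}

Let $\pi$ be a measure and let $\psi\colon V\to\F^R$. The \emph{cells} of a subspace $L\le\F^R$ are the classes of vertices $u$ that define the same functional $\langle\,\cdot\,,\psi u\rangle$ on $L$. A subspace $L$ of dimension $b$ is \emph{bad} if some cell $U$ satisfies
\[
(2^b\pi(U))^4\,\tau(\pi_U)>2^{(1+\eta/2)b}\tau .
\]

\begin{lemma}\label{l:moment}
Let $\pi$ be $s$-bounded and let $\psi$ be $s$-spread under $\pi$. If $s\le\eta b/32$, $b\le m/100$ and $b\to\infty$, then at most a $2^{-5\eps b^2}$ fraction of the $b$-dimensional subspaces are bad.
\end{lemma}
\begin{proof}
Choose $z_1,\dots,z_b\in\F^R$ and $e\in\F^b$ uniformly. Let $U=\{u:\langle z_i,\psi u\rangle=e_i\text{ for all }i\}$ and $X=(2^b\pi(U))^4\tau(\pi_U)\ge0$. Put $j=\eta b/32$. View $v\sim\pi^{4j}$ as $j$ quadruples, and let $\chi(v)$ be the product of $f$ over the edges of the corresponding $4$-cycles. Let $\ker v\le\F^{4j}$ be the space of linear relations among the vectors $(\psi v_l,1)$. All $v_l$ lie in $U$ with probability $2^{-b(4j-\dim\ker v)}$, so
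\[
\E X^j=\E_v\,\chi(v)\,|\ker v|^b .
\]
Here $|\ker v|^b$ counts $b$-tuples of vectors in $\ker v$. Group them according to their span $\mathcal K$. There are at most $2^{4ji}$ spaces $\mathcal K$ of dimension $i$, and each is spanned by at most $2^{bi}$ tuples.

The event $\mathcal K\le\ker v$ has probability at most $2^{(s-m)i}$, since it determines $i$ of the vectors $\psi v_l$ from the others. Its indicator is also an average of products $\prod_l\alpha_l(v_l)$ of characters. By Lemma~\ref{l:basic}(i), we get $|\E\,\chi(v)\one_{\mathcal K\le\ker v}|\le(2^{4s}\tau)^{\max(i,j)}$. Therefore
\[
\E X^j\le\sum_{i=0}^{4j}2^{(b+4j)i}(2^{4s}\tau)^{\max(i,j)}\le(4j+1)\big(2^{(1+\eta/4)b}\tau\big)^j .
\]
By Markov's inequality, $X>2^{(1+\eta/2)b}\tau$ with probability at most $(4j+1)2^{-\eta^2b^2/128}$. Finally, sum over the $2^b$ values of $e$. Since $R\ge m-s$, the $z_i$ are linearly independent with probability at least $1/2$, and then their span is uniform.
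\end{proof}

A \emph{flag} is a chain $0=L_0<L_1<\dots<L_b$ with $\dim L_j=j$. By Lemma~\ref{l:moment}, the number of flags with $L_b$ bad is at most
\begin{equation}\label{eq:flags}
2^{bR-\binom b2-5\eps b^2}.
\end{equation}

\begin{lemma}\label{l:bad}
Let $(\nu,\pi,\phi,\psi)$ be an $(s,\delta)$-model, and let $s\ll b\ll m$. For $x\sim\nu^b$, the event that $\phi x_1,\dots,\phi x_b$ form a basis of a bad subspace has weight at least $1/2$.
\end{lemma}
\begin{proof}
The event that the $\phi x_i$ are linearly dependent has weight at most $2b\cdot4^b2^{s-m}=o(1)$. The event $2^b\pi(N(x))<1/2$ also has weight $o(1)$. Let $n(x,u)$ be the number of noisy pairs $(x_i,u)$. For $u\sim\pi$, Lemma~\ref{l:count} gives $\E K(x)g_x(u)n(x,u)\le3\delta b$. So, outside an event of weight $1/10+o(1)$, the vertices $u\in N(x)$ with $n(x,u)\le120\delta b$ have measure at least $2^{-b-2}$.

For $u\in N(x)$, the set of noisy pairs determines the cell of $u$. As $\delta$ is small, there is a subset $U'\subseteq N(x)$ of a single cell with $\pi(U')\ge2^{-(1+\eta/8)b}$. If the span of the $\phi x_i$ were not bad, Lemma~\ref{l:basic}(i) would give $\tau(\pi_{U'})\le2^{(1+\eta)b}\tau$. This would be a step.
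\end{proof}

\subsection{Linear structure inside the source}

\begin{lemma}\label{l:rows}
There is $C=C(\eta)$ such that the following holds. Let $(\nu,\pi,\phi,\psi)$ be an $(s,\delta)$-model in which one coordinate of $\phi$ is identically $1$, and let $s\ll b\ll m$. Then there are sets $Y,B$ of $\nu$-measure at least $2^{-Cb}$, and a map $\zeta$, such that $(\nu_Y,\nu_B,\phi,\zeta)$ is a $(Cb,\delta)$-model.
\end{lemma}
\begin{proof}
All vertices are sampled from $\nu$. Put $\gamma=\eps/20$ and $r=2^{\ell+1}$, where the constant $\ell$ is large in terms of $\eta$, $\delta$ and $m/b$.

\smallskip\emph{Many neighbours in one coset.} For a $j$-tuple $x$ with $\phi$-span $L$ and a vertex $u$, define
\[
\rho(x,u)=2^{R-j}\,\E_{u'}\,g_x(u')\one[\phi u'\in\phi u+L].
\]
Fix a flag. Consider the $b$-tuples that generate it and satisfy $\rho(x_{\le j},x_{j+1})\le2^{\eps b}$ for all $j<b$. Integrating out $x_b,\dots,x_1$ in turn shows that their weight is at most $\prod_{j<b}2^{\eps b+j-R}$. By \eqref{eq:flags}, the sum of this over all flags with $L_b$ bad is $o(1)$. So Lemmas~\ref{l:bad} and~\ref{l:count} give $j<b$ such that, for $x\sim\nu^j$,
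\[
\E\,K(x)g_x(u)\rho(x,u)\one[x\text{ typical}]\ge2^{\eps b}/(4b).
\]
The left side is at most the average over $T\subseteq[j]$ of
\[
E_T=2^R\,\E\,K(x)g_x(u)g_x(u')\one[x\text{ typical}]\,\one\Big[\phi u+\phi u'=\sum_{i\in T}\phi x_i\Big].
\]
We always have $E_T\le2^{j+2s+1}$, so the sets with $|T|<r$ contribute at most $b^r2^{2s+1}$ to the average. Hence $E_T\ge2^{\eps b/2}$ for some $T$ with $|T|\ge r$.

Let $y$ consist of $u,u'$ and $r-2$ of the vertices indexed by $T$, and let $z$ be the rest of $x$. Bound the factors $g$ inside $y$ by $2^{r^2}$ in total. For fixed $z$, the average over $y$ is a value of an $r$-fold convolution on $\F^R$. As $r$ is even, this convolution is largest at $0$. Writing $\Sigma(y)=2^R\one[\sum_l\phi y_l=0]$, we obtain
\begin{equation}\label{eq:zy}
\E\,K(z)\one[z\text{ typical}]\,g_z(y)\Sigma(y)\ge2^{\eps b/2-r^2}.
\end{equation}

\emph{Many biased tuples with sum zero.} Call $y$ \emph{generic} if all its proper non-empty subtuples have absolute bias at most $\gamma2^{-r}$. The other tuples contribute $o(1)$ to \eqref{eq:zy}. To see this, fix $z$ and the offending subtuple. Averaging over a vertex outside the subtuple removes $\Sigma$ and gives a factor of at most $2^{b+2s}$. Averaging over a vertex inside it gives $O(2^{b+2s}\tau^{1/2})$, by Lemma~\ref{l:basic}(iii). Each other vertex of $y$ gives at most $2$.

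For generic $y$ we have $\E_vg_y(v)\le c(y)\coloneqq1+|\bs_\nu(y)|+\gamma$. Add a constant to $g_y$ to make its mean $c(y)$, and apply Lemma~\ref{l:count} to the measure with the corresponding density. This gives $\E_zK(z)g_z(y)\le2c(y)^b$. Since $\E\Sigma\le2^{2s}$, the tuples with $|\bs_\nu(y)|<\gamma$ contribute at most $2^{2s+1}(1+2\gamma)^b\le2^{0.4\eps b}$ to \eqref{eq:zy}. As $c(y)\le3$, it follows that
\begin{equation}\label{eq:sumzero}
\E\,\Sigma(y)\one[|\bs_\nu(y)|\ge\gamma]\ge4^{-b}.
\end{equation}

\emph{Linear relations.} Let $M=40b/\gamma^2$ and $w\sim\nu^M$. Let $p_w$ be the law of $(\phi v,Y_w(v))\in\F^{R+M}$ for $v\sim\nu$. For even $i$, put $Q_i=2^{R+M}p_w^{*i}(0)$. This is the sum of the $i$-th powers of the Fourier coefficients of $p_w$, so $2^{M+2s}\ge Q_2\ge Q_4\ge\dots\ge1$.

If $|\bs_\nu(y)|\ge\gamma$, then with probability at least $1/2$ the weight of $\sum_lY_w(y_l)$ differs from $M/2$ by at least $\gamma M/4$. By Hoeffding's inequality, at most $2^{M+1-7b}$ vectors have this property. Since $p_w^{*r}$ is largest at $0$, \eqref{eq:sumzero} yields $\E_wQ_r\ge2^{5b-2}$. Hence $Q_r\ge2^{3b}$ with probability at least $2^{-M}$.

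Fix such a $w$. Some power of two $i\le r/4$ satisfies $Q_{4i}\ge2^{-2M/\ell}Q_{2i}$. Put $\kappa=2C_0M/\ell$ and apply Lemma~\ref{l:pfr} to $p_w^{*i}$. We get an affine subspace of dimension at most $R+M-3b$ and $p_w^{*i}$-measure at least $2^{-\kappa}$. Some translate $H$ of it has $p_w(H)\ge2^{-\kappa}$. Since $\phi$ is $s$-spread, the projection of $H$ to $\F^R$ has dimension at least $m-s-\kappa\ge R-b$. So, on $H$, some $b$ coordinates of $Y_w$ are affine functions of $\phi$ and the other coordinates.

Apply Lemma~\ref{l:learn} with $M'=b$ and error $\delta/40$. By the choice of $\ell$, it gives $\nu(A),\nu(B)\ge2^{-b}$. By Markov's inequality, some fibre $Y$ of $\phi'$ in $A$ has $\nu(Y)\ge2^{-2M}$ and error probability at most $\delta/20$ against $\nu_B$. On $Y$, each $\zeta_v$ is an affine function of $\phi$. It is therefore linear in $\phi$, thanks to the constant coordinate. Lemma~\ref{l:clean} finishes the proof.
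\end{proof}

\subsection{From ordered models to squares}

An \emph{ordered $s$-model} is an $(s,\delta)$-model $(\nu,\pi,\phi,\psi)$ together with a function $\lev\colon V\to\mathbb N$ and a map $\zeta\colon V\to\F^R$ that is $s$-spread under $\nu$, subject to the following condition. Define $q$ and $\mathsf N$, with values in $\F$, by
\[
q(x,y)=\langle\zeta x,\phi y\rangle,\qquad f(x,y)=(-1)^{q(x,y)+\mathsf N(x,y)}.
\]
Then, for $x,y\sim\nu$, the probability that $\lev x\le\lev y$ and $\mathsf N(x,y)=1$ is at most $2\delta$.

\begin{lemma}\label{l:corank}
Consider an ordered $s$-model, and let $s\ll b\ll m$. For $x\sim\nu^b$, the event that the matrix $(q(x_i,x_j))$ has principal corank at least $\eps b$ has weight at least $1/3$.
\end{lemma}
\begin{proof}
By Lemma~\ref{l:count}, outside an event of weight $1/10$ there are at most $50\delta b^2$ ordered pairs with $\lev x_i\le\lev x_j$ and $\mathsf N(x_i,x_j)=1$. By Lemma~\ref{l:bad}, it suffices to show that the cliques with this property, which give a basis of a bad subspace and have principal corank less than $\eps b$, have weight $o(1)$.

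At the cost of a factor $b!$, assume that the clique is sorted by level. Fix its flag, and fix the values $\mathsf N(x_i,x_j)$ for $i<j$. There are at most $2^{\eps b^2}$ choices for these values. Given $x_1,\dots,x_j$, the vector $\phi x_{j+1}$ lies in the coset $L_{j+1}\setminus L_j$ and has prescribed products with $\zeta x_1,\dots,\zeta x_j$. By the bound on the corank, it has at most $2^{\eps b}$ possible values. Each has probability at most $2^{2s-R}$. By \eqref{eq:flags}, the total weight is at most
\[
b!\cdot2^{\eps b^2}\cdot2^{\binom b2}\cdot2^{bR-\binom b2-5\eps b^2}\cdot2^{(\eps b+2s-R)b}=o(1).\qedhere
\]
\end{proof}

An \emph{$s$-square} consists of an $s$-bounded measure $\nu$ and $s$-spread maps $\phi,\zeta\colon V\to\F^R$, with $R\le m+s$, such that the following holds for $q$ and $\mathsf N$ defined as above. For every $x$ in the support of $\nu$, each of $\mathsf N(x,y)$ and $\mathsf N(y,x)$ equals $1$ with probability $O(m^{-3/4})$ over $y\sim\nu$. An $s$-square is an ordered $s$-model with $\pi=\nu$, $\psi=\zeta$ and constant level.

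\begin{lemma}\label{l:square}
If there is an ordered $s$-model and $s\ll b\ll m$, then there is a $3b$-square.
\end{lemma}
\begin{proof}
Put $r=\lceil\eps^2b/8\rceil$. By Lemmas~\ref{l:corank} and~\ref{l:schur}, there are fixed disjoint sets $P,I$ with $|I|=r$ for which the following event has weight at least $3^{-b}/4$. The tuple $x_P$ is typical, and $q'(x_i,x_j)=0$ for all $i,j\in I$, where
\[
q'(x,y)=q(x,y)+q[x,x_P]\,q[x_P,x_P]^-q[x_P,y].
\]
Remove the variables outside $P\cup I$ using Lemma~\ref{l:count}, and fix $x_P$ by averaging. Let $\nu'=\nu_{N(x_P)}\le2^{b+1}\nu$. Let $H$ be the graph formed by the edges $xy$ of $G$ with $q'(x,y)=q'(y,x)=0$. Then an $r$-tuple drawn from $\nu'$ is a clique of $H$ with probability at least $2^{-\binom r2-2b}$.

Apply Lemma~\ref{l:kw} with $p=(1-\Lambda/r)/2$. It gives a set $A$ with $\nu'(A)\ge2^{-b}$ on which $H$ has density at least $1/2-O(1/m)$.

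We can write $q'(x,y)=\langle\zeta'x,\phi'y\rangle$, where $\zeta'$ and $\phi'$ extend $\zeta$ and $\phi$ by at most $b$ coordinates. By Lemma~\ref{l:basic}(ii) and \eqref{eq:lindsey}, each of the events $f(x,y)=1$ and $q'(x,y)=0$ has probability $1/2+o(1/m)$ under $\nu'_A$. Both contain the edge set of $H$, so $f=(-1)^{q'}$ with probability $1-O(1/m)$. Finally, delete the vertices whose error probability, in either order, exceeds $m^{-3/4}$. They have measure $o(1)$.
\end{proof}

\subsection{Reducing the noise}

\begin{lemma}\label{l:low}
Suppose that there is an $(s-1)$-square, let $s\ll b\ll m$, and put $r=\lceil\eps^2b/8\rceil$. Then there are a $2s$-bounded measure $\nu^*$, a partition of its support into $2^{o(m)}$ classes $[x]$, a non-degenerate alternating space $(E,\beta)$ with $\dim E\le m+4s$, a map $\Phi\colon V\to E$, and an $\F$-valued function $\rho$ on pairs of classes, such that:
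\begin{enumerate}[\rm(i)]
\item each fibre of $\Phi$ meets each class in a set of measure at most $2^{4s-m}$;
\item for $x,y\sim\nu^*$, we have $f(x,y)=(-1)^{\beta(\Phi x,\Phi y)+\rho([x],[y])}$ with probability at least $1-\Lambda/r$.
\end{enumerate}
\end{lemma}
\begin{proof}
\emph{Making the form alternating.} Put $\Phi_0=(\phi,\zeta)$, and view $q$ as a bilinear form on $\F^{2R}$. The form $D=q+q^T$ is non-degenerate. On vertices, $D(x,y)=\mathsf N(x,y)+\mathsf N(y,x)$.

Sample $m^{3/2}$ vertices $y_i\sim\nu$, and one more vertex $x$. By exchangeability, $\Phi_0x$ lies in the span of the $\Phi_0y_i$ with probability $1-o(1)$. Also, the vector $(D(x,y_i))_i$ has weight at most $m^{4/5}$ with probability $1-o(1)$. Fix the $y_i$ so that the set $A$ of vertices with both properties has measure at least $1/2$. Replace $\nu$ by $\nu_A$, which gives an $s$-square. Partition $A$ into $2^{o(m)}$ classes according to the vector $(D(x,y_i))_i$.

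Let $Z$ be the span of $\Phi_0(A)$. Let $Z_0\le Z$ be spanned by the differences $\Phi_0x-\Phi_0x'$ with $x,x'$ in the same class. Then $D(Z_0,Z)=0$. Considering the largest class gives $\dim Z_0\ge m-2s$, and so $\dim Z\le2R-\dim Z_0\le m+4s$.

Let $\varpi$ be a projection of $Z$ with kernel $Z_0$. Then $\varpi\Phi_0$ is constant on classes, and the form $\beta_0(z,z')=q(z,z')+q(\varpi z,\varpi z')$ is symmetric. The function $\ell(z)=\beta_0(z,z)$ is linear, and $\beta=\beta_0+\ell\otimes\ell$ is alternating. Refine the classes according to $\ell$. Let $E$ be the quotient of $Z$ by the radical of $\beta$, and let $\Phi$ be the map induced by $\Phi_0$. On $A\times A$, both $q(x,y)+\beta(\Phi x,\Phi y)$ and $D(x,y)$ depend only on the classes of $x$ and $y$.

If $x,x'$ lie in the same class and $\Phi x=\Phi x'$, then $\zeta x-\zeta x'$ is orthogonal to $\phi(A)$. The span of $\phi(A)$ has codimension at most $2s$. So each fibre of $\Phi$ meets each class in a set of $\nu$-measure at most $2^{3s-m}$.

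\smallskip\emph{From cliques to random tuples.} For $x\sim\nu^b$, let $Q$ be the matrix with off-diagonal entries $\mathsf N(x_i,x_j)$ and diagonal entries $q(x_i,x_i)$. If $x$ is a clique, then $Q=(q(x_i,x_j))$. We claim that the weight and the probability of any event determined by $Q$ differ by $o(1)$.

Delete the factors $g(x_i,x_j)$ from $K(x)$ one at a time, as in Lemma~\ref{l:count}. To estimate one deletion, fix the other vertices. Split according to the entries of $Q$ that involve exactly one of $x_i,x_j$, which gives at most $16^b$ cases. Expand the dependence on $Q_{ij}$ and $Q_{ji}$ into four characters. We are left with averages $\E\,\alpha(x_i)\alpha'(x_j)h(x_i,x_j)$, where $|\alpha|,|\alpha'|\le2^b$ and $h$ is one of
\[
f,\qquad(-1)^q,\qquad(-1)^{q^T},\qquad f\cdot(-1)^D .
\]
Each average is at most $4^b2^{-m/5}$ in absolute value. This follows from Lemma~\ref{l:basic}(ii) and \eqref{eq:lindsey}, splitting into pairs of classes in the last case. The total error is $O(b^264^b2^{-m/5})=o(1)$, as claimed.

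\smallskip\emph{A set with little noise.} By the claim, Lemma~\ref{l:corank} and Chernoff's inequality, the following holds with probability at least $1/4$. The $x_i$ are distinct, $Q$ has principal corank at least $\eps b$, and each row and column of $Q$ has at most $\sqrt m$ ones. Apply Lemma~\ref{l:schur}, and fix $P$, $I$ and $x_P$ by averaging.

Let $A'\subseteq A$ be the set of vertices $x$ for which both vectors $\mathsf N[x,x_P]$ and $\mathsf N[x_P,x]$ have weight at most $\sqrt m$. Refine the classes in $A'$ according to these two vectors; there are still $2^{o(m)}$ classes. Join distinct $x,y\in A'$ in a graph $H$ if
\[
\mathsf N(x,y)=\mathsf N[x,x_P]\,Q[P,P]^-\,\mathsf N[x_P,y],
\]
and the same holds with $x$ and $y$ exchanged. The right side depends only on the classes. An $r$-tuple drawn from $\nu$ is a clique of $H$ with probability at least $4^{-b}$. Lemma~\ref{l:kw} with $p=1-\Lambda/r$ gives a set $A^*\subseteq A'$ with $\nu(A^*)\ge m^{-2}$ on which $H$ has density at least $p$. Take $\nu^*=\nu_{A^*}$.
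\end{proof}

\subsection{Proof of Proposition~\ref{p:step}}

Choose constant multiples $s_0\ll b_1\ll\dots\ll b_{t+2}\ll m$, where each ratio is also small in terms of the constant $C$ of Lemma~\ref{l:rows}. Lemma~\ref{l:model} gives an $(s_0,\delta)$-model $(\nu,\pi,\phi,\psi)$. Put $Y_0=V$. For $i=1,\dots,t$, apply Lemma~\ref{l:rows} to $(\nu_{Y_{i-1}},\pi,\phi,\psi)$ with $b=b_i$. This gives sets $Y_i,B_i\subseteq Y_{i-1}$ and a map $\zeta_i$.

We may assume that the sets $B_i$ are disjoint. Indeed, replace each vertex by $t$ non-adjacent copies sharing its measure, and put $B_i$ in the $i$-th copy. This preserves our hypotheses and creates no step.

On $B_i$, set $\lev=i$ and $\zeta=\zeta_i$. If $y\in B_j$ with $j>i$, then $y$ is a copy of a vertex in $Y_i$, so $\Pp_{x\sim\nu_{B_i}}(\mathsf N(x,y)=1)\le\delta$. Under the source $\frac1t\sum_i\nu_{B_i}$, two vertices have the same level with probability $\delta$. We have therefore built an ordered $3Cb_t$-model. Lemma~\ref{l:square} gives a $3b_{t+1}$-square. Apply Lemma~\ref{l:low} with $s=3b_{t+1}+1$ and $b=b_{t+2}$. We use its conclusion to construct a step.

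\paragraph{Choosing classes.} Put $j=\lfloor\eta r/(10^4\Lambda)\rfloor$, so that $s\ll j\ll m$. Choose classes $X_0,\dots,X_j$ independently according to $\nu^*$, and write $\nu_i=\nu^*_{X_i}$. For $i<l$, let $n_{il}$ be the probability that the identity in Lemma~\ref{l:low}(ii) fails for a pair drawn from $\nu_i\times\nu_l$. Its mean is at most $\Lambda/r$. So we can fix the classes in such a way that each has measure at least $2^{-s}$, and
\begin{equation}\label{eq:nil}
\sum_{1\le i<l\le j}n_{il}\le\frac{2\eta j}{10^4},\qquad\sum_{l=1}^jn_{0l}\le\frac{4\eta}{10^4}.
\end{equation}
Each $\nu_i$ is $3s$-bounded, and $\Phi$ is $5s$-spread under it. Thus $p_i(z)\coloneqq|E|\,\nu_i(\Phi^{-1}(z))\le2^{9s}$ for all $z\in E$.

\paragraph{A template.} Consider the alternating form on $\F^{j+1}$ with entries $\rho(X_i,X_l)$ for $0\le i<l\le j$. Divide by its radical and add hyperbolic planes. This gives a non-degenerate space $Z_1$ of dimension $j+1$ or $j+2$, containing vectors $z_0,\dots,z_j$ whose products are $\rho(X_i,X_l)$ for $i<l$. Let $Z_2$ be a non-degenerate space of dimension $40s$, with a totally isotropic subspace $L$ of dimension $20s$. Embed the orthogonal sum $Z=Z_1\perp Z_2$ in $E$, and write $k=\dim Z\le j+2+40s$. Put
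\[
S_0=(z_0+Z^\perp)\setminus\{0\},\qquad S_i=(z_i+L)\setminus\{0\}\quad(1\le i\le j).
\]
Each of these sets has at least $2^{20s-1}$ elements. Moreover, $\beta(a,a')=\rho(X_i,X_l)$ whenever $a\in S_i$, $a'\in S_l$ and $i<l$.

\paragraph{A random copy of the template.} Let $\Gamma$ be a uniformly random isometry of $E$. For distinct non-zero $a,a'$, the pair $(\Gamma a,\Gamma a')$ is uniform among the pairs of distinct non-zero vectors with product $\beta(a,a')$. Hence its law is at most $3$ times the uniform measure on $E^2$. By \eqref{eq:lindsey}, both $\E\,p_i(\Gamma a)$ and $\E\,p_i(\Gamma a)p_i(\Gamma a')$ equal $1\pm2^{-m/4}$. So the average of $p_i$ over $\Gamma S_i$ has mean $1+o(1)$ and variance $O(2^{-11s}+2^{-m/4})$. With probability $1-o(1)$, all these averages are at least $1/2$. Call this event $\mathcal E$.

On $\mathcal E$, let $\nu_i'$ be $\nu_i$ conditioned on $\Phi^{-1}(\Gamma S_i)$. A pair drawn from $\nu'_i\times\nu'_l$ is an edge of $G$ whenever it satisfies the identity in Lemma~\ref{l:low}(ii). Let $h(z,z')\le2^{18s}$ be $|E|^2$ times the $(\nu_i\times\nu_l)$-measure of the pairs that violate this identity and have image $(z,z')$ under $\Phi$. The mean of $h$ over $E^2$ is $n_{il}$. Therefore the probability that $\mathcal E$ holds and a pair drawn from $\nu'_i\times\nu'_l$ is a non-edge is at most
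\[
4\,\E_{a\in S_i,\,a'\in S_l}\,\E_\Gamma\,h(\Gamma a,\Gamma a')\le12n_{il}+4\cdot2^{18s}\cdot2^{1-20s}=12n_{il}+o(m^{-2}).
\]

Next, $\Gamma Z$ is uniform among the non-degenerate $k$-dimensional subspaces, and these form at least a quarter of all $k$-dimensional subspaces. Apply Lemma~\ref{l:moment} with reservoir $\nu_0$ and the functionals $\beta(\,\cdot\,,\Phi u)$. It shows that $\Gamma Z$ is bad with probability $o(1)$.

Sample $x_i\sim\nu'_i$ for $1\le i\le j$. By \eqref{eq:nil} and Markov's inequality, with positive probability all of the following hold:
\begin{itemize}
\item $\mathcal E$ occurs and $\Gamma Z$ is not bad;
\item at most $\eta j/40$ of the pairs $x_ix_l$ are non-edges;
\item at least half of $\nu'_0$ is adjacent to every $x_i$.
\end{itemize}
Deleting one vertex from each non-edge leaves a clique $x$ with $|x|\ge(1-\eta/40)j$. The set $U=N(x)\cap X_0\cap\Phi^{-1}(\Gamma S_0)$ lies in a single cell of $\Gamma Z$, and $\nu_0(U)\ge|S_0|/(4|E|)\ge2^{-k-3}$. By Lemma~\ref{l:basic}(i), and since $s\ll j$,
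\[
\tau\big((\nu_0)_U\big)\le2^{12+(1+\eta/2)k}\tau\le2^{(1+\eta)|x|}\tau .
\]
This is a step, contrary to our assumption. Proposition~\ref{p:step} follows, and with it Theorems~\ref{th:tau} and~\ref{th:main}.\qed

\section{Concluding Remarks}\label{s:conc}

We have determined the leading term of the clique number and the independence number guaranteed by the spectrum at density $1/2$. Our argument does not treat smaller densities, because it relies on the identity $f^2=1$. We expect that $(n,d,\lambda)$-graphs with $d\le n/2$ contain cliques of order $(2-o(1))\log(d/\lambda)/\log(n/d)$ as this quantity grows. If so, the construction in~\cite{BIP20} has the right leading term for large $k$, and the greedy exponent $2k-3$ does not.

We have also not settled the questions of~\cite{DLKM} on induced cycles and on universality. Does every graph as in Theorem~\ref{th:main} contain all graphs on $(2-o(1))\log_2(d/\lambda)$ vertices as induced subgraphs? Our proof passes freely to subsets of a single common neighbourhood, whereas a general graph requires many candidate sets to be maintained at once.

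\end{document}
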